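\documentclass[11pt]{amsart}
\usepackage[top=35mm, bottom=35mm, left=30mm, right=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{example*}{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\Lim}{\mathrm{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
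\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}

\title{A threefold sumset theorem for random walks on arbitrary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every subset of a countably infinite group that a random walk visits with positive density contains a product of three infinite sets. No amenability, symmetry or moment assumption is needed. As a consequence, we obtain an infinite recurrence theorem for arbitrary stationary actions.
\end{abstract}

\maketitle

Ergodic theory has been very successful at finding patterns in sets of which nothing is known except that they are large. For a long time these patterns were finite, as in Szemer\'edi's theorem. Erd\H{o}s conjectured that positive density also forces an infinite pattern, the sum of two infinite sets. This was confirmed by Moreira, Richter, and Robertson \cite{MRR}. Kra, Moreira, Richter, and Robertson \cite{KMRR} then used the structure theory of measure-preserving systems to treat more summands.

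\begin{theorem*}[Kra--Moreira--Richter--Robertson]
Every set $A\subset\N$ of positive upper Banach density contains, for every $k\in\N$, a sum $B_1+\dots+B_k$ of $k$ infinite sets.
\end{theorem*}

Shorter proofs for two summands are given in \cite{Host,Short}, and the survey \cite{Problems} asks how far such results extend to other groups. The theorem is now known for all countably infinite abelian groups by work of Li and Su \cite{LiSu}, see also \cite{AJS}. For amenable groups, a set of positive density along a two-sided F{\o}lner sequence contains a product of two infinite sets \cite[Theorem 1.3]{MRR}. Martin-Pizarro and Palac\'in \cite{MP} obtain longer products under hypotheses on an invariant Keisler measure. All of this work starts from an invariant notion of density and so does not apply to, say, free groups.

On a general countable group $G$, the natural substitute for a F{\o}lner sequence is a random walk. Given a probability measure $m$ on $G$, define the \textbf{upper $m$-density} of $A\subset G$ as
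\begin{equation*}
  d_m^*(A) := \limsup_{N\to\infty}\,\sup_{M\geq 0}\,\frac1N\sum_{r=M+1}^{M+N} m^{*r}(A).
\end{equation*}
Such densities correspond to stationary instead of invariant measures. They have been used to find finite patterns \cite{FG10,FG13} and to study products of large sets \cite{BF,Bjorklund}. Edeko \cite{Edeko} extended the Furstenberg--Zimmer structure theorem to stationary actions. He names the sumset theorem among the applications of the classical structure theory and asks whether recurrence results and related applications can be had in the stationary setting, too.

The lack of an invariant measure is not the only obstacle. The proof in \cite{KMRR} relies on a measure on cubes that is symmetric in the summands, and this symmetry fails in the simplest examples.

\begin{example*}
Let $m$ be the uniform measure on the two generators of the free group $F_2$, and let $A$ be the set of positive words in which the first generator is in the majority. Then $d_m^*(A)=1/2$. If $g_1,g_2,g_3$ are independent random words of very different lengths, then with high probability $g_1g_2g_3\in A$ if and only if the longest of the three lies in $A$. Thus, iterated limits of $\1_A(g_1g_2g_3)$ in different orders may be independent of each other. An infinite product set inside $A$, however, requires all six of them to equal $1$.
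\end{example*}

Is there nevertheless a sumset theorem for stationary densities? We show that there is one for up to three factors, with no restriction on the group.

\begin{theorem*}
Let $G$ be a countable group and $m$ a probability measure on $G$ whose support generates an infinite subgroup. Then every $A\subset G$ with $d_m^*(A)>0$ contains a product $B_1B_2B_3$ of three infinite sets.
\end{theorem*}

We prove more precisely that the three sets can almost surely be cut out of two independent trajectories of the walk, see Theorem~\ref{thm:main}. We know of no published result of this kind for a nonamenable group, even with two factors. The theorem applies to spherical densities in free groups, to dense languages, and to finite colorings of arbitrary infinite groups. For amenable groups it extends \cite[Theorem 1.3]{MRR} from two to three factors (Corollary~\ref{cor:applications}). It also yields the following recurrence theorem (Corollary~\ref{cor:stationary}).

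\begin{theorem*}
Let $(G,m)$ be as above, $(G,m)\curvearrowright(X,\mu)$ a stationary action, and $E\subset X$ measurable. Then for almost every $x\in E$ there are infinite sets $B_1,B_2,B_3\subset G$ with $B_1B_2B_3x\subset E$.
\end{theorem*}

The proof has two main ingredients. First, although the group preserves no measure, moving the point at which a trajectory is cut into two factors does. Together with a splicing argument, this allows us to interchange enough limits to make up for the missing symmetry (Proposition~\ref{prop:swap}). Second, we describe exactly how the six iterated limits depend on each other (Proposition~\ref{prop:markov}). This description takes the place of a structure theorem.

Several ideas are borrowed. The reduction to iterated limits is a noncommutative form of the Erd\H{o}s cubes of \cite{KMRR}. Letting all limits share one trajectory is modeled on the stationary joinings of \cite[Section 3]{FG10}. The sampling lemma is a standard device from the Aldous--Hoover theory of exchangeable arrays \cite[Chapter 7]{KalSym}, and the final use of Lebesgue's density theorem follows the proof of hypergraph removal by Elek and Szegedy \cite{ES}. We do not settle the case of four or more factors, see Remark~\ref{rem:four}.

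\textbf{Organization.} Section~\ref{sec:arrays} reduces the problem to one about iterated limits and outlines the strategy. In Section~\ref{sec:limits} we construct these limits at random. Section~\ref{sec:symmetry} establishes their symmetries and Section~\ref{sec:independence} their independence properties. Section~\ref{sec:main} contains the proof of the main theorem and its consequences.

\textbf{Terminology \& assumptions.} Throughout, $G$, $m$, and $A$ are as in the main theorem and $\delta:=d_m^*(A)>0$. All probability spaces are standard. The symbols $i,j,l$ denote the numbers $1,2,3$ in some order. We write the value of a mean as an integral.

We fix a Banach limit $\Lim$ with $\Lim_r\, m^{*r}(A)=\delta$, obtained as an ultrafilter limit of averages over suitable intervals. It is applied to sequences indexed by $\Z$ by ignoring negative indices, and to bounded sequences in a Hilbert space in the weak sense. By the mean ergodic theorem, $\Lim_r\,U^{r}v=\Lim_r\,U^{-r}v$ is the projection of $v$ onto the fixed space of the unitary operator $U$. The vector $v=\Lim_r\, m^{*r}\in\ell^2(G)$ satisfies $m*v=v$. By strict convexity it is invariant under the infinite group generated by the support of $m$, so it vanishes. Hence
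\begin{equation}\label{eq:null}
  \Lim_r\, m^{*r}(Z)=0\qquad\text{for every finite } Z\subset G.
\end{equation}

We identify families of random variables with the $\sigma$-algebras they generate and write $\cA\perp\cB\mid\cC$ for conditional independence. Besides the chain rule, we frequently use the following elementary fact.
\begin{itemize}
\item[(CI)] If $\cA_1,\cA_2,\dots$ are independent given $\cC$ and $\cB_r\subset\cA_r$, then they are also independent given $\cC\vee\bigvee_r\cB_r$, and the conditional law of $\cA_r$ is then the one given $\cC\vee\cB_r$.
\end{itemize}

\section{Erd\H{o}s arrays and the classical strategy}\label{sec:arrays}

We begin with the link between infinite product sets and iterated limits. A \textbf{field} is a function $G^3\to\{0,1\}$. The fields form a compact metrizable space under pointwise convergence. For a field $y$ and $g\in G$, let $y|_{l,g}$ be the field obtained by freezing the $l$-th argument of $y$ at $g$. We set
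\begin{equation*}
  y_\emptyset(g_1,g_2,g_3):=\1_A(g_1g_2g_3).
\end{equation*}

\begin{definition}
Consider fields $y_u$ indexed by the words $u$ in the letters $1,2,3$ without repetitions, with $y_\emptyset$ as above. They form an \textbf{Erd\H{o}s array} if for each $l$ there is a sequence $(g_{l,r})_{r\in\N}$ of distinct elements of $G$ such that
\begin{equation*}
  y_{ul}=\lim_{r\to\infty} y_u|_{l,g_{l,r}}\qquad\text{for all words $u$ not containing $l$.}
\end{equation*}
\end{definition}

The field $y_u$ does not depend on the arguments listed in $u$. In particular, $y_{ijl}$ is a constant, namely the iterated limit of $\1_A(g_1g_2g_3)$ in which $g_i$ tends to infinity first and $g_l$ last.

\begin{lemma}\label{lem:greedy}
If $(y_u)$ is an Erd\H{o}s array with $y_w=1$ for all six words $w$ of length three, then there are infinite sets $B_l\subset\{g_{l,r}\mid r\in\N\}$ with $B_1B_2B_3\subset A$.
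\end{lemma}

\begin{proof}
Call a triple of finite sets $F_1,F_2,F_3\subset G$ good if, for every word $u$, one has $y_u(g_1,g_2,g_3)=1$ whenever $g_l\in F_l$ for all $l$ not occurring in $u$. By assumption, the triple of empty sets is good. A good triple remains good if $g_{l,r}$ is added to $F_l$ for large enough $r$. Indeed, this creates finitely many new conditions on the fields $y_u|_{l,g_{l,r}}$, and the limits $y_{ul}$ satisfy them. Enlarging the three sets in turn and taking unions yields $B_1,B_2,B_3$. The conditions for $u=\emptyset$ say that $B_1B_2B_3\subset A$.
\end{proof}

\begin{remark}
For $G=\Z$, one constructs a random array in which $y_u$ only depends on the set of letters in $u$. The six conditions then collapse to one, which has probability $\delta$. Since this is impossible in general, we keep all six orders and make them as independent as the definition permits. We shall show that they are conditionally independent, that their conditional probabilities are governed by nine independent random variables, and that these probabilities have a common average. This will suffice to make them equal to $1$ simultaneously.
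\end{remark}

\section{Random limits along a random walk}\label{sec:limits}

In this section we construct a random Erd\H{o}s array. We actually take infinitely many limits in each of the three arguments. The additional ones serve as samples in later sections.

\textbf{Random limits.} Let $\lambda$ be a mean on a countable set $I$, let $K$ be a compact metric space, and let $(X_n)_{n\in I}$ be $K$-valued random variables that are measurable with respect to a $\sigma$-algebra $\cB$. A random variable $X$ is a \textbf{$\lambda$-limit of $(X_n)$ over $\cB$} if
\begin{equation}\label{eq:limit}
  \E[h\,\varphi(X)]=\int\E[h\,\varphi(X_n)]\ud\lambda(n)\qquad\text{for all } h\in L^1(\cB),\ \varphi\in C(K).
\end{equation}

\begin{lemma}\label{lem:limits}
In this situation, the following hold.
\begin{enumerate}[label=(\roman*)]
\item There is a random probability measure $\kappa$ on $K$ such that $X$ is a $\lambda$-limit over $\cB$ if and only if its conditional law given $\cB$ is $\kappa$. It does not depend on $\cB$ and is measurable with respect to $(X_n)_{n\in I'}$ whenever $\lambda(I')=1$.
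\item If $X$ is a $\lambda$-limit over $\cB$ and $\Phi$ is a $\cB$-measurable random continuous map $K\to K'$ taking countably many values, then $\Phi(X)$ is a $\lambda$-limit of $(\Phi(X_n))$ over $\cB$.
\end{enumerate}
\end{lemma}

\begin{proof}
The weak* integral $\varphi\mapsto\int\varphi(X_n)\ud\lambda(n)$ is a positive unital operator from $C(K)$ to $L^\infty$. Its values lie in the weak*-closed subspace of functions measurable with respect to $(X_n)_{n\in I'}$. Since $C(K)$ is separable, the Riesz representation theorem provides $\kappa$. For (ii), apply \eqref{eq:limit} on each level set of $\Phi$ and sum.
\end{proof}

\textbf{The environment.} Let $\omega=(\omega_r)_{r\in\Z}$ and $\omega'=(\omega'_r)_{r\in\Z}$ consist of independent random elements of $G$ with law $m$. We call $(\omega,\omega')$ the \textbf{environment}. Write $\omega(s,t]:=\omega_{s+1}\cdots\omega_t$ for $s\leq t$ and $\omega(s,t]:=\omega(t,s]^{-1}$ for $s>t$, and likewise for $\omega'$. On the index sets $I_1=\Z$, $I_2=\Z^2$, and $I_3=\Z$ define
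\begin{equation*}
  \gamma_1(s):=\omega(-s,0],\qquad \gamma_2(a,b):=\omega(0,a]\,\omega'(-b,0],\qquad \gamma_3(t):=\omega'(0,t],
\end{equation*}
together with the translation invariant means
\begin{equation*}
  \lambda_1:=\Lim_s,\qquad \lambda_2:=\Lim_b\Lim_a,\qquad \lambda_3:=\Lim_t.
\end{equation*}
For $n\in I_l$, we write $n\geq N$ if all coordinates of $n$ are at least $N$. Such indices have full mean. If $s,a,b,t\geq0$, then $\gamma_1(s)\gamma_2(a,b)\gamma_3(t)$ has law $m^{*(s+a+b+t)}$. For a field $y$ and $n\in I_l$, we abbreviate $y[n]:=y|_{l,\gamma_l(n)}$, and we freeze several arguments in the same way.

\begin{construction}[The array]
From now on, a \textbf{letter} is an element of $\{1,2,3\}\times\N_0$, and its \textbf{class} is its first coordinate. The letter $(l,0)$ is called \textbf{main} and is denoted by $l$. The others are \textbf{auxiliary}, and $l'$ stands for an arbitrary auxiliary letter of class $l$. A \textbf{word} is a sequence of letters of distinct classes, and it is \textbf{full} if it has length three.

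To every word $u$ we shall attach a random field $y_u$ that does not depend on the arguments whose classes occur in $u$. For full words, we write $\xi_u\in\{0,1\}$ for the constant value of $y_u$. For $0\leq d\leq3$, we use the following notation.
\begin{itemize}
\item $\cL_d$ is generated by the environment and the $y_u$ with $u$ of length at most $d$.
\item $U_l^d$ is the set of words of length less than $d$ without a letter of class $l$.
\item $\cM_l^d$ is generated by the environment and the $y_u$ with $u\in U_l^d$.
\item $Y_p^d:=(y_{up})_{u\in U_l^d}$ is the \textbf{column} of a letter $p$ of class $l$.
\end{itemize}
\end{construction}

\begin{proposition}\label{prop:array}
There are random fields $(y_u)$, with $y_\emptyset$ as in Section~\ref{sec:arrays}, such that the following hold for $d=1,2,3$, where $l$ is the class of $p$.
\begin{enumerate}[label=\textup{(A\arabic*)}]
\item Given $\cL_{d-1}$, the columns $Y_p^d$ of all letters are independent, and the conditional law of $Y_p^d$ is measurable with respect to $\cM_l^d\vee Y_p^{d-1}$.
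\item $Y_p^d$ is a $\lambda_l$-limit of $(y_u[n])_{u\in U_l^d}$, $n\in I_l$, over $\cM_l^d$.
\end{enumerate}
These properties determine the joint law of the fields and the environment. Moreover:
\begin{enumerate}[label=\textup{(A\arabic*)},resume]
\item If $U_l^{d-1}\subset U\subset U_l^d$, then the conditional law of $(y_{up})_{u\in U}$ given $\cL_{d-1}$ is measurable with respect to $Y_p^{d-1}$ and the fields $y_u[n]$ with $u\in U$ and $0\leq n\in I_l$.
\item Given $\cM_l^d$, the columns $Y_p^d$ of the letters of class $l$ are independent and identically distributed.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose the fields of length less than $d$ have been constructed. Let $\kappa_l^d$ be the random measure that Lemma~\ref{lem:limits} associates with $(y_u[n])_{u\in U_l^d}$. Its marginal on a set $U$ of coordinates is the random measure associated with $(y_u[n])_{u\in U}$. In particular, its marginal on $U_l^{d-1}$ is $\kappa_l^{d-1}$. Suppose also that
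\begin{equation}\label{eq:consistent}
  \text{given $\cM_l^d$, the columns $Y_p^{d-1}$ of class $l$ are independent with law $\kappa_l^{d-1}$.}
\end{equation}
Conditionally on $\cL_{d-1}$ and independently for all $p$, sample $Y_p^d$ from $\kappa_l^d$ conditioned on the coordinates in $U_l^{d-1}$ being $Y_p^{d-1}$. By \eqref{eq:consistent}, this is well-defined almost surely and satisfies (A1)--(A4). It is also the only choice compatible with (A1) and (A2).

It remains to verify \eqref{eq:consistent}. It is void for $d=1$, and for $d=2$ it follows from (A1) and (A2) for $d=1$. The $\sigma$-algebra $\cM_l^3$ arises from $\cM_l^2$ by adding the fields of length two that avoid the class $l$. By (A1) and (A3) for $d=2$, their conditional law given $\cL_1$ and the columns $Y_p^2$ of class $l$ is $\cM_l^2$-measurable. Hence adding them does not change the conditional law of these columns, and \eqref{eq:consistent} for $d=3$ follows from (A2) and (A4) for $d=2$.
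\end{proof}

By uniqueness, the joint law is \textbf{exchangeable}, i.e., invariant under permutations of the letters within their classes. For $S\subset\{1,2,3\}$, let $\cF_S$ be generated by the environment and the fields $y_u$ for which all main letters of $u$ lie in $S$. We write $\cF_\emptyset$, $\cF_i$, and $\cF_{ij}$. An \textbf{entry} with word $u$ is a random variable $y_u(g_1,g_2,g_3)$ in which each $g_l$ is either a fixed group element or of the form $\gamma_l(n)$.

\begin{lemma}[Sampling]\label{lem:sampling}
Let $\cA$ be a family of entries, possibly together with the environment. Suppose that replacing the main letter $l$ by an auxiliary letter of class $l$ in a member of $\cA$ always gives a member of $\cA$. If $\cB\subset\cA$ contains all members that do not involve the letter $l$, then $\cA\perp\cF_{ij}\mid\cB$.
\end{lemma}

\begin{proof}
Let $Y$ be a bounded function of finitely many members of $\cA$, and let $Y_r$ arise from $Y$ by replacing $l$ with $(l,r)$. Let $Z$ be a bounded function of the environment and finitely many fields not involving $l$. For large $r$, the letter $(l,r)$ occurs in neither $Y$ nor $Z$, so $\E[YZ]=\E[Y_rZ]$ by exchangeability. Thus $Y_r\to\E(Y\mid\cF_{ij})$ weakly in $L^2$. It follows that $\E(Y\mid\cF_{ij})$ is measurable with respect to the members of $\cA$ not involving $l$. This is the claim for the smallest admissible $\cB$, and the chain rule gives it for all others.
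\end{proof}

\begin{lemma}\label{lem:removal}
Let $\varphi$ be a function of finitely many entries whose words either do not contain the main letter $l$ or end with it. For $n\in I_l$, let $\varphi_n$ arise from $\varphi$ by replacing each $y_{ul}$ with $y_u[n]$. Then
\begin{equation*}
  \E[h\varphi]=\int\E[h\varphi_n]\ud\lambda_l(n)\qquad\text{for all } h\in L^1(\cF_{ij}).
\end{equation*}
\end{lemma}

\begin{proof}
Let $Y$ be a function of finitely many values of the fields in $Y_l^3$. By (A4), the copies $Y_r$ from the preceding proof converge weakly to $\E(Y\mid\cM_l^3)$. Hence $\E(Y\mid\cF_{ij})=\E(Y\mid\cM_l^3)$, so that $Y_l^3$ is a $\lambda_l$-limit over $\cF_{ij}$. Now apply Lemma~\ref{lem:limits}(ii).
\end{proof}

We refer to an application of this lemma as \textbf{removing} the letter $l$.

\begin{lemma}\label{lem:erdos}
Almost surely, the fields $y_u$ with $u$ a word in the main letters form an Erd\H{o}s array. The sequences can be chosen as $g_{l,r}=\gamma_l(n_{l,r})$, where all coordinates of $n_{l,r}$ tend to $+\infty$.
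\end{lemma}

\begin{proof}
Fix $l$, a clopen subset $O$ of the space in which $Y_l^3$ takes values, a finite set $Z\subset G$, and $N\in\N$. Let $h$ be the indicator function of the event that there is no $n\geq N$ with $\gamma_l(n)\notin Z$ and $(y_u[n])_u\in O$. By \eqref{eq:limit} and \eqref{eq:null},
\begin{equation*}
  \E[h\,\1_O(Y_l^3)]\leq\int\Prob(\gamma_l(n)\in Z)\ud\lambda_l(n)=0.
\end{equation*}
There are only countably many choices of $(l,O,Z,N)$. So, almost surely, every neighborhood of $Y_l^3$ contains $(y_u[n])_u$ for some $n\geq N$ with $\gamma_l(n)\notin Z$, whatever $Z$ and $N$ are.
\end{proof}

\section{Symmetries of the array}\label{sec:symmetry}

The product $\gamma_1(s)\gamma_2(a,b)\gamma_3(t)$ does not remember where the trajectories $\omega$ and $\omega'$ were cut. In this section we turn this observation into two measure-preserving transformations and use them to interchange limits.

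We work on the canonical space of all environments and fields. Let $J$ replace $\omega$ by the shifted sequence $(\omega_{r+1})_r$ and every $y_u$ by $\tau y_u$. Let $J'$ shift $\omega'$ in the same way and replace every $y_u$ by $\tau'y_u$. Here
\begin{align*}
  (\tau y)(g_1,g_2,g_3)&:=y(g_1\omega_1^{-1},\,\omega_1g_2,\,g_3),\\
  (\tau' y)(g_1,g_2,g_3)&:=y(g_1,\,g_2(\omega'_1)^{-1},\,\omega'_1g_3).
\end{align*}
The maps $J$ and $J'$ are invertible and commute.

\begin{lemma}\label{lem:shift}
The maps $J$ and $J'$ are measure-preserving, and for every word $u$
\begin{align*}
  y_u[s,(a,b),t]\circ J&=y_u[s-1,(a+1,b),t],\\
  y_u[s,(a,b),t]\circ J'&=y_u[s,(a,b-1),t+1].
\end{align*}
In particular, $\xi_u$ is invariant under both maps for every full word $u$.
\end{lemma}

\begin{proof}
We have $\gamma_1(s)\circ J=\gamma_1(s-1)\omega_1$ and $\gamma_2(a,b)\circ J=\omega_1^{-1}\gamma_2(a+1,b)$. Therefore, $y_u[n]\circ J=\tau(y_u[\tilde n])$ for $n\in I_l$, where $\tilde n$ is $s-1$, $(a+1,b)$, or $t$ according to the class $l$. This gives the first identity.

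The transformed environment has the original law and $\tau y_\emptyset=y_\emptyset$. The transformed fields satisfy (A1), because all $\sigma$-algebras conditioned on there contain the environment and are thus unchanged. They satisfy (A2) by Lemma~\ref{lem:limits}(ii) and the translation invariance of $\lambda_l$. By the uniqueness in Proposition~\ref{prop:array}, $J$ preserves the law. The argument for $J'$ is the same.
\end{proof}

The mean $\lambda_2$ lets $a$ tend to infinity before $b$, which suits $J$ but not $J'$. The next lemma removes this asymmetry. It is the point at which we use that the steps of the walk are independent. Let $\cO$ be generated by $(\omega_r)_{r\leq0}$, $(\omega'_r)_{r\geq1}$, and the fields $y_u$ for which $u$ has no letter of class $2$.

\begin{lemma}[Splicing]\label{lem:splice}
Let $\Phi\colon G\to\R$ be a uniformly bounded, $\cO$-measurable random function and $h\in L^1$. Then
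\begin{equation*}
  \Lim_b\Lim_a\,\E[h\,\Phi(\gamma_2(a,b))]=\Lim_a\Lim_b\,\E[h\,\Phi(\gamma_2(a,b))].
\end{equation*}
\end{lemma}

\begin{proof}
Let $\cC$ be generated by $(\omega_r)_{r\geq1}$ and $(\omega'_r)_{r\leq0}$. For $s,t\geq0$, the elements $\gamma_1(s)$ and $\gamma_3(t)$ only depend on the remaining steps. Hence (A1) and (A3) for $d=1,2$ show that $\cO$ is independent of $\cC$.

We may replace $h$ by its conditional expectation onto $\cC\vee\cO$. By linearity and approximation, we may then assume that $h=h_1h_2$, where $h_2$ is $\cO$-measurable and $h_1$ depends only on $\omega_1,\dots,\omega_N$ and $\omega'_{-N+1},\dots,\omega'_0$. For $a,b\geq N$ we have
\begin{equation*}
  \gamma_2(a,b)=\omega(0,N]\,g\,\omega'(-N,0],
\end{equation*}
where $g$ has law $m^{*(a+b-2N)}$ and is independent of $\cO$ and of these $2N$ steps. So the expectation is a function of $a+b$, and both sides equal its Banach limit.
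\end{proof}

\begin{proposition}[Interchanging limits]\label{prop:swap}
Fix $0\leq n_l\in I_l$ and finitely many words $u$ that contain neither of the main letters $i$ and $j$. If $l=2$, assume that each of them has a letter of class $2$. Let $\Lambda(n_i,n_j)$ be a fixed function of the entries $y_u[n_1,n_2,n_3]$. Then for all $h\in L^2(\cF_l)$
\begin{equation*}
  \iint\E[h\Lambda(n_i,n_j)]\ud\lambda_i(n_i)\ud\lambda_j(n_j)=\iint\E[h\Lambda(n_i,n_j)]\ud\lambda_j(n_j)\ud\lambda_i(n_i).
\end{equation*}
\end{proposition}

\begin{proof}
Let $P$ and $P'$ be the orthogonal projections in $L^2$ onto the functions invariant under $J$ and $J'$, respectively. They commute.

\emph{The classes $1$ and $3$.} Here no entry depends on $n_2$, so $\Lambda(s,t)=\Lambda(0,0)\circ J^{-s}J'^{\,t}$ by Lemma~\ref{lem:shift}. Both sides equal $\E[h\,PP'\Lambda(0,0)]$.

\emph{The classes $1$ and $2$.} By Lemma~\ref{lem:shift},
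\begin{equation*}
  \Lambda(s,a,b)=\Lambda(0,s+a,b)\circ J^{-s}=\Lambda(s+a,0,b)\circ J^{a}.
\end{equation*}
In particular, $P\Lambda(0,r,b)=P\Lambda(r,0,b)$. The two expressions give, as weak limits in $L^2$,
\begin{align*}
  \Lim_s\Lim_b\Lim_a\,\Lambda(s,a,b)&=\Lim_s\big(\Lim_b\Lim_r\,\Lambda(0,r,b)\big)\circ J^{-s}=\Lim_b\Lim_r\,P\Lambda(0,r,b),\\
  \Lim_b\Lim_a\Lim_s\,\Lambda(s,a,b)&=\Lim_b\Lim_a\big(\Lim_r\,\Lambda(r,0,b)\big)\circ J^{a}=\Lim_b\Lim_r\,P\Lambda(r,0,b).
\end{align*}
The right-hand sides agree.

\emph{The classes $2$ and $3$.} The same computation with $J'$ in place of $J$ yields
\begin{equation*}
  \Lim_t\Lim_a\Lim_b\,\Lambda(a,b,t)=\Lim_a\Lim_b\Lim_t\,\Lambda(a,b,t).
\end{equation*}
It remains to show that, after pairing with $h$, we may replace $\Lim_a\Lim_b$ by $\Lim_b\Lim_a$ on either side. Since entries take only two values, we may assume by linearity that $\Lambda$ is a product of two factors. The first involves only words with a letter of class $2$ and thus does not depend on $(a,b)$. The second involves only words without such a letter. For fixed $t\geq0$, the second factor has the form $\Phi(\gamma_2(a,b))$ with an $\cO$-measurable $\Phi$, because $n_1\geq0$. Thus Lemma~\ref{lem:splice} applies to the left-hand side.

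On the right-hand side, Lemma~\ref{lem:removal} shows that $\Lim_t\,\E[h\Lambda(a,b,t)]=\E[h\tilde\Lambda(a,b)]$, where $\tilde\Lambda$ arises by appending the main letter $3$ to all words that have no letter of class $3$. This is again a product of two such factors, so Lemma~\ref{lem:splice} applies as well.
\end{proof}

We now single out the parts of the array that will govern the six variables $\xi_{ijl}$. In each of the following sequences, the auxiliary letters run through their classes:
\begin{equation*}
  z_l:=(\xi_{i'j'l},\,\xi_{j'i'l})_{i',j'},\qquad
  z_{ij}:=(\xi_{l'ij})_{l'},\qquad
  x_{ij}:=(\xi_{l'ij},\,\xi_{il'j})_{l'}.
\end{equation*}
Thus $z_l$ is $\cF_l$-measurable, $x_{ij}$ is $\cF_{ij}$-measurable, and $z_{ij}$ is a part of $x_{ij}$. Set
\begin{equation*}
  \Theta:=\cF_\emptyset\vee z_1\vee z_2\vee z_3,\qquad \cR_i:=\cF_i\vee x_{ij}\vee x_{il}.
\end{equation*}
For a full word $w$ in the main letters, let $Z^w$ be the triple whose $l$-th coordinate is $z_{ij}$ if $i$ precedes $j$ in $w$, and $z_{ji}$ otherwise.

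\begin{corollary}\label{cor:symmetry}
The array has the following symmetries.
\begin{enumerate}[label=(\roman*)]
\item The pairs $(z_{jl},\xi_{ijl})$ and $(z_{lj},\xi_{ilj})$ have the same conditional law given $\Theta\vee\cR_i$.
\item The conditional law of $(Z^w,\xi_w)$ given $\Theta$ is the same for all six $w$, and $\E\xi_w=\delta$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) Let $h\in L^2(\cF_i)$ and let $\varphi$ be a function of finitely many coordinates of
\begin{equation*}
  (z_j,\,z_l,\,x_{ij},\,x_{il},\,z_{jl},\,\xi_{ijl}).
\end{equation*}
Remove first $l$ and then $j$. This expresses $\E[h\varphi]$ as an iterated mean of $\E[h\Lambda(n_j,n_l)]$, where $\Lambda$ is as in Proposition~\ref{prop:swap} and all of its words have a letter of class $i$. If $(z_{jl},\xi_{ijl})$ is replaced by $(z_{lj},\xi_{ilj})$ and we remove first $j$ and then $l$, we obtain the same $\Lambda$ with the means in the opposite order. Indeed, in both cases the last two coordinates turn into $(y_{i'}[n_j,n_l])_{i'}$ and $y_i[n_j,n_l]$. Proposition~\ref{prop:swap} gives the claim.

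(ii) Let $h\in L^2(\cF_\emptyset)$ and let $\varphi$ be a function of finitely many coordinates of $(z_1,z_2,z_3,Z^w,\xi_w)$. Removing the letters of $w$ from right to left expresses $\E[h\varphi]$ as a threefold iterated mean of a function that does not depend on $w$. By (i), exchanging the last two letters of $w$ does not change the value. By Proposition~\ref{prop:swap}, applied for every fixed $n_3\geq0$ or $n_1\geq0$, the words $123$ and $213$ give the same value, and so do $231$ and $321$. This connects all six words:
\begin{equation*}
  132\sim123\sim213\sim231\sim321\sim312.
\end{equation*}
Finally, $\E\xi_{123}=\Lim_t\Lim_b\Lim_a\Lim_s\,m^{*(s+a+b+t)}(A)=\delta$.
\end{proof}

\section{Conditional independence in the array}\label{sec:independence}

The goal of this section is the following description of the dependence between the six iterated limits. Write $\cR:=\cR_1\vee\cR_2\vee\cR_3$ and note that $\Theta\subset\cR$.

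\begin{proposition}\label{prop:markov}
The array has the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\cR_1$, $\cR_2$, and $\cR_3$ are independent given $\Theta$.
\item The six variables $\xi_{ijl}$ are independent given $\cR$.
\item $\E(\xi_{ijl}\mid\cR)$ is measurable with respect to $\Theta\vee\cR_i\vee z_{jl}$.
\end{enumerate}
\end{proposition}

We start with what follows from exchangeability alone. Set $\cF_*:=\cF_1\vee\cF_2\vee\cF_3$.

\begin{lemma}\label{lem:sets}
The $\sigma$-algebras $\cF_1,\cF_2,\cF_3$ are independent given $\cF_\emptyset$. Moreover,
\begin{equation}\label{eq:pairs}
  \cF_{ij}\perp\cF_{il}\vee\cF_{jl}\mid\cF_i\vee\cF_j.
\end{equation}
In particular, $\cF_{12},\cF_{13},\cF_{23}$ are independent given $\cF_*$, and the conditional law of $\cF_{ij}$ is the one given $\cF_i\vee\cF_j$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:sampling} for the letter $l$ to the generators of $\cF_l$ and to those of $\cF_{il}\vee\cF_{jl}$.
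\end{proof}

Next, we separate the two orders of a pair of letters. Let $\cE_{ij}$ be the family of fields $y_u$ for which $u$ contains $i$, ends with $j$, and does not contain the main letter $l$.

\begin{lemma}\label{lem:orders}
We have $\cE_{ij}\perp\cE_{ji}\mid\cF_i\vee\cF_j$.
\end{lemma}

\begin{proof}
Let $\cL'$ be generated by the environment and all fields of length at most two other than $y_{ij}$ and $y_{ji}$. These two belong to different columns, so they are independent given $\cL'$ by (A1) and (CI).

Let $R$ be the family of all $\xi_u$ such that $u$ ends with neither $i$ nor $j$ and does not contain both. By (A1), the families $Y_j^3$, $Y_i^3$, and $R$ are independent given $\cL_2$. By (A1) and (A3), their conditional laws are measurable with respect to $\cL'\vee y_{ij}$, $\cL'\vee y_{ji}$, and $\cL'$, respectively. Hence $Y_j^3$, $Y_i^3$, and $R$ are independent given $\cL'$.

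Now condition in addition on $R$, on the fields in $Y_j^3$ that do not involve $i$, and on the fields in $Y_i^3$ that do not involve $j$. The resulting $\sigma$-algebra is $\cF_{il}\vee\cF_{jl}$, so $\cE_{ij}\perp\cE_{ji}\mid\cF_{il}\vee\cF_{jl}$ by (CI). Since both families are $\cF_{ij}$-measurable, the claim follows from \eqref{eq:pairs}.
\end{proof}

The next lemma is the key step. Two limits with the same last letter could a priori be correlated in a way that is not visible from any sample. We rule this out using Lemma~\ref{lem:shift}. Set
\begin{equation*}
  \cH_l:=\cF_i\vee\cF_j\vee x_{ij}\vee x_{ji}\vee x_{il}\vee x_{jl}\vee z_l.
\end{equation*}
Then $\Theta\vee\cR_i\vee z_{jl}\subset\cH_l\subset\cR$.

\begin{lemma}\label{lem:uniform}
The conditional expectation $\E(\xi_{ijl}\mid\cH_l\vee\xi_{jil})$ is measurable with respect to $\Theta\vee\cR_i\vee z_{jl}$.
\end{lemma}

\begin{proof}
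For letters $p$ of class $i$ and $q$ of class $j$, and for $n\in I_l$, set
\begin{equation*}
  \Gamma_{pq}(n):=\big((\xi_{l'pq},\,\xi_{pl'q})_{l'},\ y_{pq}[n]\big),\qquad
  \Sigma(n):=\big(\Gamma_{pq}(n)\big)_{(p,q)\neq(i,j)}.
\end{equation*}
Define $\Gamma_{pq}(\infty)$ and $\Sigma(\infty)$ in the same way with $\xi_{pql}$ in place of $y_{pq}[n]$. Then $\Gamma_{ij}(\infty)=(x_{ij},\xi_{ijl})$. The family $\Sigma(\infty)$ is measurable with respect to $\Theta\vee\cR_i\vee z_{jl}$, since $\Gamma_{i'j}(\infty)$ is a function of $(z_j,z_{jl})$, $\Gamma_{ij'}(\infty)$ is $\cF_i\vee x_{il}$-measurable, and $\Gamma_{i'j'}(\infty)$ is $\cF_\emptyset\vee z_l$-measurable.

We first claim that, for every $n\in I_l$,
\begin{equation}\label{eq:finite}
  \Gamma_{ij}(n)\perp\cF_i\vee\cF_j\vee\cE_{ji}\mid\Sigma(n).
\end{equation}
Note that $\Sigma(n)$ is $\cF_i\vee\cF_j$-measurable. By Lemma~\ref{lem:orders}, the conditional law of $\Gamma_{ij}(n)$ given $\cF_i\vee\cF_j\vee\cE_{ji}$ is the one given $\cF_i\vee\cF_j$. Lemma~\ref{lem:sampling} for the letter $i$, applied to $\cF_i$ together with all $\Gamma_{pq}(n)$, shows that this is the law given $\cF_i\vee\Sigma(n)$. The same lemma for the letter $j$, applied to the $\Gamma_{pq}(n)$ alone, shows that it is the law given $\Sigma(n)$. This proves \eqref{eq:finite}.

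To pass to the limit, we need \eqref{eq:finite} to hold uniformly in $n$. By Lemma~\ref{lem:shift}, the pair $(\Gamma_{ij}(n),\Sigma(n))$ is obtained from $(\Gamma_{ij}(0),\Sigma(0))$ by composition with powers of $J$ and $J'$. So its law does not depend on $n$. By Lemma~\ref{lem:removal}, the law for $n=\infty$ is the same. Hence, for a function $\varphi$ of finitely many coordinates, there is a single bounded Borel function $\Phi$ such that
\begin{equation*}
  \E\big(\varphi(\Gamma_{ij}(n))\bigm|\Sigma(n)\big)=\Phi(\Sigma(n))\qquad\text{for all } n\in I_l.
\end{equation*}
Let $h$ be bounded and $\cF_i\vee\cF_j\vee x_{ji}$-measurable. Let $\chi(n)$ be a function of finitely many $y_u[n]$, where the words $u\neq ij$ have length two and no letter of class $l$. Let $\chi(\infty)$ be the same function of the $\xi_{ul}$. By \eqref{eq:finite},
\begin{equation}\label{eq:orth}
  \E\Big[\big(\varphi(\Gamma_{ij}(n))-\Phi(\Sigma(n))\big)\,h\,\chi(n)\Big]=0
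\end{equation}
for all $n\in I_l$. Approximate $\Phi$ by functions of finitely many coordinates in $L^1$ of the common law of the $\Sigma(n)$. The error in \eqref{eq:orth} is then small uniformly in $n\in I_l\cup\{\infty\}$, so Lemma~\ref{lem:removal} shows that \eqref{eq:orth} also holds for $n=\infty$.

The variables $\xi_{ul}$ that may occur in $\chi(\infty)$ are the coordinates of $z_l$, $x_{il}$, $x_{jl}$, and $\xi_{jil}$. So the products $h\chi(\infty)$ generate
\begin{equation*}
  \cK:=\cF_i\vee\cF_j\vee x_{ji}\vee z_l\vee x_{il}\vee x_{jl}\vee\xi_{jil},
\end{equation*}
which contains $\Sigma(\infty)$. We have shown that $(x_{ij},\xi_{ijl})\perp\cK\mid\Sigma(\infty)$. Since $\cK\vee x_{ij}=\cH_l\vee\xi_{jil}$, the chain rule gives
\begin{equation*}
  \E(\xi_{ijl}\mid\cH_l\vee\xi_{jil})=\E(\xi_{ijl}\mid\Sigma(\infty)\vee x_{ij}).\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:markov}]
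(i) By Lemmas~\ref{lem:sets} and~\ref{lem:orders}, the six $x_{ij}$ are independent given $\cF_*$, and the conditional law of $x_{ij}$ is the one given $\cF_i\vee\cF_j$. Lemma~\ref{lem:sampling} for the letter $i$, applied to $\cF_i\vee x_{ij}\vee z_j$, shows that this law is $\cF_i\vee z_j$-measurable. By Lemma~\ref{lem:sets} and (CI), the $\cF_i$ are independent given $\Theta$. Together, these facts give (i).

(ii) and (iii). Set $\Xi_l:=(\xi_{ijl},\xi_{jil})$ and $\cF^*:=\cF_{12}\vee\cF_{13}\vee\cF_{23}$. The latter is generated by $\cL_2$ and all $\xi_u$ other than the six under consideration. The $\Xi_l$ lie in different columns, so they are independent given $\cF^*$ by (A1) and (CI). Two applications of Lemma~\ref{lem:sampling}, for the letters $i$ and $j$, yield
\begin{align*}
  \Xi_l&\perp\cF_{jl}\mid\cF_{ij}\vee\cF_{il}\vee x_{jl},\\
  \Xi_l&\perp\cF_{il}\mid\cF_{ij}\vee x_{jl}\vee x_{il}\vee z_l.
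\end{align*}
In each case, the family $\cA$ consists of $\Xi_l$ and the generators of the $\sigma$-algebra conditioned on. Thus the conditional law of $\Xi_l$ given $\cF^*$ is measurable with respect to $\cF_{ij}\vee x_{il}\vee x_{jl}\vee z_l$.

By Lemma~\ref{lem:sets} and (CI), the three $\cF_{ij}$ are independent given $\cR$, and the conditional law of $\cF_{ij}$ is measurable with respect to $\cF_i\vee\cF_j\vee x_{ij}\vee x_{ji}$. Consequently, $\Xi_1,\Xi_2,\Xi_3$ are independent given $\cR$, and the conditional law of $\Xi_l$ given $\cR$ is the one given $\cH_l$. By Lemma~\ref{lem:uniform}, the two coordinates of $\Xi_l$ are independent given $\cH_l$, and their conditional expectations are as stated in (iii).
\end{proof}

\section{The product set theorem for random walks}\label{sec:main}

We now combine the symmetries with the independence properties.

\begin{proposition}\label{prop:positive}
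With positive probability, $\xi_w=1$ for all six full words $w$ in the main letters.
\end{proposition}

\begin{proof}
Let $\theta$ and $\rho_i$ be random variables with values in standard Borel spaces that generate $\Theta$ and $\cR_i$. By Proposition~\ref{prop:markov}(iii) and Corollary~\ref{cor:symmetry}(i), there is for each $i$ a single Borel function $\Psi_i$ with values in $[0,1]$ such that
\begin{equation*}
  \E(\xi_{ijl}\mid\cR)=\Psi_i(\theta,\rho_i,z_{jl}),\qquad \E(\xi_{ilj}\mid\cR)=\Psi_i(\theta,\rho_i,z_{lj}).
\end{equation*}
From now on we condition on a typical value of $\theta$ for which $\E(\xi_w\mid\theta)>0$. Since $\delta>0$, such values form a set of positive measure.

By Corollary~\ref{cor:symmetry}(ii), the triples $Z^w$ have a common law. If $w$ begins with $i$, then the $i$-th coordinate of $Z^w$ is a function of $\rho_j$ or $\rho_l$, whereas the other two are functions of $\rho_i$. By Proposition~\ref{prop:markov}(i), each coordinate of the common law is therefore independent of the other two. So this law is a product $\nu_1\otimes\nu_2\otimes\nu_3$. In particular, $(z_{ij},z_{il})$ has law $\nu_l\otimes\nu_j$.

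Every probability kernel into a standard Borel space is the image of Lebesgue measure on $[0,1]$ under a measurable family of maps \cite[Lemma 3.22]{KalFound}. Since the $\rho_i$ are independent, we may therefore realize their joint law by means of nine independent uniform variables $v_{ij},u_i\in[0,1]$ in the form
\begin{equation*}
  z_{ij}=\zeta_l(v_{ij}),\qquad \rho_i=R_i(z_{ij},z_{il},u_i).
\end{equation*}
Here $\zeta_l$ pushes Lebesgue measure to $\nu_l$, and in the second formula we take $j<l$. For $v=(v_1,v_2,v_3)\in[0,1]^3$ and $u\in[0,1]$, set
\begin{equation*}
  \psi_i(v,u):=\Psi_i\big(\theta,\,R_i(\zeta_l(v_l),\zeta_j(v_j),u),\,\zeta_i(v_i)\big).
\end{equation*}
Form the triple $v^w$ from the $v_{ij}$ in the same way that $Z^w$ is formed from the $z_{ij}$, and let $w_1$ be the first letter of $w$. By Proposition~\ref{prop:markov}(ii), the probability in question is
\begin{equation}\label{eq:product}
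  \E\prod_w\psi_{w_1}(v^w,u_{w_1}).
\end{equation}

For almost every $v$, the integral $\int_0^1\psi_i(v,u)\ud u$ is the conditional expectation of $\xi_w$ given $Z^w=(\zeta_1(v_1),\zeta_2(v_2),\zeta_3(v_3))$, where $w$ begins with $i$. By Corollary~\ref{cor:symmetry}(ii), it does not depend on $i$. By the choice of $\theta$, it is positive on a set of positive measure. Hence the points $(v,u_1,u_2,u_3)\in[0,1]^6$ with $\psi_i(v,u_i)>0$ for all $i$ form a set of positive measure. By Lebesgue's density theorem, it contains an interior point $(\bar v,\bar u_1,\bar u_2,\bar u_3)$ of the cube such that $(\bar v,\bar u_i)$ is a density point of $\{\psi_i>0\}\subset[0,1]^4$ for each $i$.

Condition on the event that $|v_{ij}-\bar v_l|<\varepsilon$ and $|u_i-\bar u_i|<\varepsilon$ for all indices, which has positive probability. Then each $(v^w,u_{w_1})$ is uniformly distributed on a cube centered at $(\bar v,\bar u_{w_1})$. For small $\varepsilon$, each of the six factors in \eqref{eq:product} thus vanishes with conditional probability less than $1/6$. Therefore, \eqref{eq:product} is positive.
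\end{proof}

\begin{theorem}\label{thm:main}
Let $G$ be a countable group, $m$ a probability measure on $G$ whose support generates an infinite subgroup, and $A\subset G$ with $d_m^*(A)>0$. Then for almost every environment $(\omega,\omega')$ there are sequences $s_r,a_r,b_r,t_r\to+\infty$ of positive integers such that the sets
\begin{equation*}
  B_1=\{\omega(-s_r,0]\}_{r\in\N},\qquad
  B_2=\{\omega(0,a_r]\,\omega'(-b_r,0]\}_{r\in\N},\qquad
  B_3=\{\omega'(0,t_r]\}_{r\in\N}
\end{equation*}
are infinite and satisfy $B_1B_2B_3\subset A$.
\end{theorem}

\begin{proof}
The set of environments for which such sequences exist is analytic and hence measurable. By Lemma~\ref{lem:erdos}, Proposition~\ref{prop:positive}, and Lemma~\ref{lem:greedy}, it has positive measure. It is invariant under shifting $\omega$, as one sees by replacing $(s_r,a_r)$ with $(s_r\pm1,a_r\mp1)$ and discarding finitely many terms. Likewise, it is invariant under shifting $\omega'$. Since the two shifts act ergodically together, the set has full measure.
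\end{proof}

Recall that an action of $G$ on a probability space $(X,\mu)$ is \textbf{stationary} if $m*\mu=\mu$.

\begin{corollary}\label{cor:stationary}
Let $(G,m)\curvearrowright(X,\mu)$ be a stationary action and $E\subset X$ measurable. Then for almost every $x\in E$ there are infinite sets $B_1,B_2,B_3\subset G$ with $B_1B_2B_3x\subset E$.
\end{corollary}

\begin{proof}
Let $E_0$ be the set of $x\in E$ for which $\{g\mid gx\in E\}$ has upper $m$-density zero. By Theorem~\ref{thm:main}, it suffices to show that $\mu(E_0)=0$. By stationarity, $P_mf(x):=\sum_gm(g)f(gx)$ defines a contraction on $L^2(\mu)$. The averages of $P_m^r\1_{E_0}$ tend to zero on $E_0$. By the mean ergodic theorem, they converge in $L^2$ to $Q\1_{E_0}$, where $Q$ is an orthogonal projection that fixes the constants. Hence $0=\langle Q\1_{E_0},\1_{E_0}\rangle\geq\mu(E_0)^2$.
\end{proof}

Suitable choices of $m$ give statements in which no random walk appears.

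\begin{corollary}\label{cor:applications}
In each of the following cases, $A$ contains a product of three infinite sets.
\begin{enumerate}[label=(\roman*)]
\item $A$ is a subset of a nonabelian free group of finite rank with
\begin{equation*}
  \limsup_{N\to\infty}\frac1N\sum_{r=1}^N\frac{|A\cap S_r|}{|S_r|}>0,
\end{equation*}
where $S_r$ is the sphere of radius $r$.
\item $A$ is a set of words over a finite alphabet that satisfies the same condition, where $S_r$ is the set of words of length $r$ and the product is concatenation.
\item $A$ is a suitable color class of any given finite coloring of an infinite group.
\item $A$ has positive upper density along a two-sided F{\o}lner sequence in a countably infinite amenable group.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) Let $m$ define the simple random walk. Each $m^{*r}$ is uniform on spheres. As the walk has positive drift, there is $C\in\N$ such that, for large $N$, it visits all of $S_1,\dots,S_N$ by time $CN$ with probability at least $1/2$. Hence $\sum_{r\leq CN}m^{*r}(A)\geq\frac12\sum_{r\leq N}|A\cap S_r|/|S_r|$ and $d_m^*(A)>0$.

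(ii) Let $m$ be uniform on the alphabet inside the free group it generates. The sets in Theorem~\ref{thm:main} then consist of positive words.

(iii) Take any $m$ of infinite support on a countably infinite subgroup. Since $d_m^*$ is subadditive, some color has positive upper $m$-density.

(iv) We use the construction of Kaimanovich--Vershik \cite{KV} and Rosenblatt \cite{Rosenblatt}. Pass to a subsequence $(F_k)$ of the F{\o}lner sequence such that $|A\cap F_k|/|F_k|\to\alpha>0$ and such that $|gF_kg'\,\triangle\,F_k|\leq|F_k|/k$ whenever $g$ and $g'$ are products of at most $k^2$ elements of $F_1\cup\dots\cup F_{k-1}$. Let a step of the walk consist in choosing $k$ with probability $1/(k(k+1))$ and then a uniform element of $F_k$. Among $r$ steps, some index is at least $r^{3/4}$ with probability tending to $1$. Two equal indices of this size occur with probability at most $r^2\sum_{k\geq r^{3/4}}k^{-4}\to0$. So with probability tending to $1$, the largest index $k$ is unique and satisfies $k^2\geq r$. Conditionally on the indices and on the other steps, the product is then uniform on a set $gF_kg'$ as above. Thus $m^{*r}(A)\to\alpha$.
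\end{proof}

\begin{remark}\label{rem:four}
The restriction to three factors enters through Lemma~\ref{lem:uniform}. There, the last letter is replaced by a single index $n$, and the maps $J$ and $J'$ make the dependence on $n$ uniform. With four factors, one also has to compare words that begin with the same two letters and end with the same two letters, in both possible orders. The single index is then replaced by two different iterated limits, and we have no corresponding uniformity. We do not know whether Theorem~\ref{thm:main} holds for four or more factors, even for the simple random walk on a free group.
\end{remark}

\end{document}
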